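\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\g{{\mathfrak g}}
\def\ii{{\mathfrak i}}
\def\aa{{\mathfrak a}}
\def\vol{\operatorname{vol}}
\def\dv{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}
\def\Ric{\operatorname{Ric}}
\def\Hess{\operatorname{Hess}}

\begin{document}

\title[Extension of local homogeneity]{Extension of local homogeneity for unimodular connections and Lorentz metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when a geometric structure on a compact manifold which is locally homogeneous on a dense open set is locally homogeneous everywhere. We prove that this holds for smooth unimodular affine connections on surfaces, and for smooth Lorentz metrics in every dimension. In particular, a compact Lorentz manifold whose isometry group has a dense orbit is locally homogeneous.

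We also show that it fails for real analytic unimodular connections in every dimension $n\geq 6$, and for real analytic pseudo-Riemannian metrics of large index.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric which is locally homogeneous on a dense open set is locally homogeneous everywhere~\cite{PTV}. When the structure group is noncompact, the curvature can run to the boundary of its orbit, and this may fail. Dumitrescu~\cite{Du09} proved that it still holds for real analytic connections on compact surfaces which are \emph{unimodular}, that is, which have a parallel volume form. He left open what happens without unimodularity, without analyticity, and in higher dimension. Dumitrescu and Guillot~\cite{DG} settled the first point by constructing analytic counterexamples on the torus. We take up the other two.

\begin{theorem}\label{surfaces}
Let $\nabla$ be a smooth unimodular affine connection, with arbitrary torsion, on a compact connected surface $M$. If $\nabla$ is locally homogeneous on a dense open set, then it is locally homogeneous on $M$.
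\end{theorem}

The local models on different components of the open set need not be the same, and the Killing fields are not assumed to preserve the volume. Killing fields of analytic structures extend along paths~\cite{Nomizu,Amores,Gro}, so in the analytic case homogeneity on one nonempty open set gives homogeneity on a dense one. Theorem~\ref{surfaces} therefore contains the main theorem of~\cite{Du09}. In the smooth case density is necessary, as one sees by perturbing a flat torus in a disc.

In higher dimension the answer is negative.

\begin{theorem}\label{connections}
For every $n\geq 6$, there is a compact connected $n$-manifold with a real analytic, torsion free, unimodular affine connection which is locally homogeneous off a submanifold of codimension two, but not on the whole manifold.
\end{theorem}

\begin{theorem}\label{metrics}
For all $p,q\geq 90$, there is a compact connected real analytic pseudo-Riemannian manifold of signature $(p,q)$ which is locally homogeneous on a dense open set, but not everywhere.
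\end{theorem}

In Lorentz signature, however, there is no restriction on the dimension.

\begin{theorem}\label{lorentz}
A smooth Lorentz metric on a compact connected manifold which is locally homogeneous on a dense open set is locally homogeneous everywhere.
\end{theorem}

These questions come from Gromov's open-dense orbit theorem~\cite{Gro,DAG}: if the local automorphisms of a rigid geometric structure have a dense orbit, the structure is locally homogeneous on a dense open set. Whether this set is the whole manifold is discussed in~\cite[7.3.C]{DAG}. Fisher~\cite{Fisher} conjectured that it is, for rigid $G$-structures on compact manifolds whose automorphism group has a dense orbit. Theorem~\ref{lorentz} settles the Lorentz case.

\begin{corollary}\label{dense}
If the isometry group of a compact connected smooth Lorentz manifold has a dense orbit, the manifold is locally homogeneous. The same holds for the pseudogroup of local isometries.
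\end{corollary}

In dimension three, Theorem~\ref{lorentz} was known for analytic metrics~\cite{Du08}. For smooth metrics in dimension three, Frances~\cite{Frances} proved it when the local Killing algebras have dimension at least four, and deduced the first assertion of Corollary~\ref{dense}; Zeghib~\cite{Zeghib} had treated nonequicontinuous isometric flows. In higher dimension there was Melnick's theorem on complete analytic metrics with semisimple Killing algebra~\cite{Melnick}. In dimension three, Theorem~\ref{lorentz} also answers the compact case of Question~1 in~\cite{DM}.

Our results leave two gaps. We do not decide the case of unimodular connections in dimensions $3$, $4$ and $5$, nor that of metrics of index between $2$ and $89$; the bound $90$ is only what our construction gives. We also make no claim about Fisher's conjecture in higher signature.

Several ingredients are borrowed. The use of divergences and of the determinant of a basis of Killing fields comes from~\cite{Du09}. Closed orbits of the curvature are used in~\cite{Du08,DM,Frances}. Null lines aligned with all the curvature tensors are a theme of general relativity, see~\cite{Hervik,AW}. The gluing in Theorem~\ref{connections} is a higher dimensional version of the one in~\cite{DG}.

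Section~\ref{prelim} recalls the link between Killing fields and orbits of the curvature. Theorem~\ref{surfaces} is proved in Section~\ref{secsurf} and Theorem~\ref{lorentz} in Section~\ref{seclor}. Section~\ref{secex} constructs the examples of Theorems~\ref{connections} and~\ref{metrics}.

\section{Curvature orbits and local Killing fields}\label{prelim}

Let $M$ be a compact connected $n$-manifold without boundary. We consider three kinds of smooth structure, each with a structure group $H$: a connection, with $H=GL(n,\RR)$; a connection together with a parallel volume form, with $H=SL(n,\RR)$; a Lorentz metric, with $H=O(1,n-1)$. A \emph{Killing field} is a local vector field preserving the structure. The structure is \emph{locally homogeneous} on an open set if the Killing fields span the tangent space at each of its points.

Norms and lengths refer to an auxiliary Riemannian metric on $M$. We write $a\lesssim b$ if $a\leq cb$ with $c$ independent of the point, and $a\asymp b$ if $a\lesssim b\lesssim a$.

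Let $B$ be the principal $H$-bundle of adapted frames. Let $\kappa^r$ be the equivariant map on $B$ which lists the components of the torsion $T$, of the curvature $R$, and of their covariant derivatives up to order $r$. Let $\kappa$ be the whole sequence. We denote by $\nu(x)$ the dimension of the stabilizer in $H$ of $\kappa(b)$, for a frame $b$ over $x$. This function is upper semicontinuous.

The soldering and connection forms make up a coframe on $B$. Its structure functions and their derivatives up to order $r$ are equivalent to $\kappa^r$. Cartan's theorem on regular coframes~\cite[Chapter 14]{Olver} thus reads: \emph{if $\kappa^r$ and $\kappa^{r+1}$ have the same constant rank near $b$, then every vector in $\ker d_b\kappa^r$ is the value of the lift of a Killing field.} The following consequence is in the spirit of~\cite{Singer,Gro}.

\begin{lemma}\label{singer}
Assume that the structure is locally homogeneous on a dense open set. If $\nu$ is constant on an open set $W$, then the structure is locally homogeneous on $W$, and its isotropy algebra there is the Lie algebra of the stabilizer of $\kappa$.
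\end{lemma}

\begin{proof}
Fix $b$ over $W$, and choose $r$ such that the stabilizer of $\kappa^r(b)$ has dimension $\nu$. Near $b$, the stabilizers of $\kappa^r$ and $\kappa^{r+1}$ have dimension $\nu$, so both maps have rank $\dim H-\nu$ along the fibers. Over the locally homogeneous set, lifted Killing fields annihilate $\kappa$ and project onto $TM$, so the total rank is also $\dim H-\nu$. By density this is true near $b$, and Cartan's theorem applies. The kernel of $d_b\kappa^r$ projects onto the tangent space of $M$, and its vertical part is the stabilizer algebra.
\end{proof}

Under the hypothesis of the lemma, let $V$ be a connected component of the open set where $\nu$ is minimal. It is locally homogeneous, and our goal is always to prove that $V=M$.

Over $V$, the map $\kappa$ takes its values in one orbit $H\kappa_0$. The stabilizer $I$ of $\kappa_0$ is algebraic; let $\ii$ be its Lie algebra. Fix $r$ such that $I$ is the stabilizer of $\kappa_0^r$. The frames over $V$ with $\kappa=\kappa_0$ form a principal $I$-bundle $Q$. Let $\hat V$ be a component of $Q/I^0$; it is a finite cover of $V$. Each tensor fixed by $\ii$ defines a tensor field on $\hat V$ which is preserved by all Killing fields. We call these fields \emph{invariant}. Invariant functions are constant. Three remarks will be used repeatedly.

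\smallskip
(A) A point of $\overline V$ over which $\kappa^r$ takes the value $\kappa_0^r$ lies in $V$, because $\nu$ is minimal there. In particular $Q$ is closed in $B$.

(B) Killing fields extend along paths in $\hat V$. Along a path, $(K,\nabla K)$ solves a linear differential equation whose coefficients are defined on all of $M$. Hence, along a path of finite length, the size of $(K,\nabla K)$ is uniformly comparable with a fixed norm $\|K\|$ on the Killing algebra $\g$.

(C) If there is a parallel volume, $\hat V$ has finite volume. A complete vector field on $\hat V$ with constant divergence is then divergence free.

\section{Unimodular connections on surfaces}\label{secsurf}

Let $\nabla$ be as in Theorem~\ref{surfaces}, with parallel area form $\vol$. The torsion identifies with a one-form. The curvature is trace free and identifies with a quadratic form. By the Clebsch--Gordan formula, their covariant derivatives split into components lying in bundles $S^dT^*M\otimes(\Lambda^2T^*M)^{\otimes m}$. Each component is bounded on $M$.

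\begin{proposition}\label{free}
Let $H$ be $GL(2,\RR)$ or $SL(2,\RR)$, and assume that the corresponding structure is locally homogeneous on a dense open set. If $\ii=0$, then $V=M$.
\end{proposition}

Here $\hat V$ carries an invariant frame, in which the Christoffel symbols are constant. Let $\vol_0=s\vol$ be an invariant area form, with $s>0$. The form $\sigma=d\log s$ is invariant, since $\nabla\vol_0=\sigma\otimes\vol_0$. We call \emph{slabs} the subsets $\{c^{-1}\leq s\leq c\}$ of $\hat V$.

\begin{lemma}\label{boundedform}
Some nonzero invariant one-form $\omega$ is bounded on every slab.
\end{lemma}

\begin{proof}
We may assume that the invariant coframe is unbounded along a sequence $x_j$ in a slab. Its singular values there are $a_j\to\infty$ and a number $\asymp a_j^{-1}$. After extraction, the least expanded direction converges to the direction of an invariant form $\omega$. Then $|\omega(x_j)|\gtrsim a_j^{-1}$, and $|\lambda(x_j)|\asymp a_j$ for each complex invariant form $\lambda$ not proportional to $\omega$.

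A nonzero component of $\kappa$ factors, up to a constant, as
$$t=\omega^{i}\lambda_1\cdots\lambda_{d-i}\otimes\vol_0^{\,m},$$
where the $\lambda$'s are complex invariant forms not proportional to $\omega$. On a slab, $|t|\asymp|\omega|^i\prod|\lambda_l|$. Since $t$ is bounded along $x_j$, we get $2i\geq d$.

On any slab, $|\omega||\lambda_l|\gtrsim|\omega\wedge\lambda_l|\asymp1$. So if $2i>d$ for some component, $\omega$ is bounded on every slab. Otherwise, all the products $|\omega||\lambda_l|$ are bounded on slabs. The forms $\lambda_l$ arising from all the components must include two independent ones. Indeed, if not, every component would be a multiple of $(\omega\lambda)^{d/2}\otimes\vol_0^{\,m}$ for a single $\lambda$, and a one parameter subgroup of $SL(2,\RR)$ would fix $\kappa_0$. Writing $\omega$ as a combination of these two forms, we get $|\omega|^2\lesssim1$ on slabs.
\end{proof}

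\begin{lemma}\label{completefield}
If an invariant vector field $E$ is bounded on every slab, then $\sigma(E)=0$ and $\iota_E\vol_0$ is closed.
\end{lemma}

\begin{proof}
Since $\sigma(E)$ is constant, an orbit of $E$ stays in a slab during any finite time interval. So it has finite length and converges in $M$. Along it, the invariant frame differs from a parallel frame by a one parameter group of matrices, so it converges to a frame. By (A), the field $E$ is complete. By (C), its flow preserves $\vol$. As this flow multiplies $s$ by $e^{t\sigma(E)}$, Poincar\'e recurrence gives $\sigma(E)=0$. Hence $E$ preserves $\vol_0$ too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{free}]
Apply Lemma~\ref{completefield} to the field $E$ defined by $\iota_E\vol_0=\omega$. We find that $\omega$ is closed and that $\sigma$ is a multiple of $\omega$.

Let $K_1,K_2$ be a local basis of $\g$, and let $f=\vol_0(K_1,K_2)$. Then $K\cdot f=(\tr\ad K)f$, so $d\log|f|$ is a closed invariant form. If $\g$ is abelian, it vanishes. If not, the closed invariant forms make up a line, and it is a multiple of $\omega$. In both cases $d\log s$ and $d\log|f|$ are bounded on slabs.

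Given a slab, it follows that along any short enough path in $\hat V$ starting from it, $s$ and $|f|$ stay in compact subsets of $(0,\infty)$. The bound on the length depends only on the slab. By (B), the fields $K_1,K_2$ then form a bounded frame with bounded inverse along the path. An invariant field $Y$ satisfies $\nabla_{K_i}Y=\nabla_YK_i+T(K_i,Y)$. So the invariant frame solves a linear equation with bounded coefficients, and converges to a frame at the end of the path. By (A), a short path in $M$ starting from the slab cannot leave $V$. Consequently the slabs are compact.

Lemma~\ref{completefield} now applies to all invariant fields, so $\sigma=0$. Thus $\hat V$ is itself a slab, and $V=M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surfaces}]
Take first $H=GL(2,\RR)$. By Proposition~\ref{free}, we may assume that $\nu>0$ everywhere. We claim that the divergence free Killing fields are transitive at each point where $\nabla$ is locally homogeneous.

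A Killing field $K$ has constant divergence, because $L_K\vol$ is parallel. The claim is clear if all these constants vanish. It is also clear if one of them is nonzero on the isotropy, for then any Killing field can be corrected by an element of the isotropy.

In the remaining case, $\sigma(K)=\dv K$ defines a nonzero closed one-form preserved by the Killing fields. The isotropy algebra is nonzero, trace free and fixes $\sigma$, so it is nilpotent. Hence $T$ and $R$ are constant multiples of $\sigma$ and $\sigma^2$, and $\nabla\sigma$ is a constant combination of $\sigma\otimes\sigma$ and an area form preserved by the Killing fields. Since $d\sigma=0$ and $\sigma(T(\cdot,\cdot))=0$, the tensor $\nabla\sigma$ is symmetric, so it is a multiple of $\sigma\otimes\sigma$. All the covariant derivatives of $T$ and $R$ are then multiples of powers of $\sigma$. They are fixed by every endomorphism $A$ with $\sigma\circ A=0$, including some of nonzero trace. This contradicts Lemma~\ref{singer} and proves the claim.

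We may therefore take $H=SL(2,\RR)$. We may assume that $(T,R)$ is not identically zero, and, by Proposition~\ref{free} again, that $\nu>0$ everywhere. A nonzero linear or quadratic form has a one dimensional stabilizer. So $\dim\ii=1$, the pair $(T,R)$ is nonzero on $V$, and it vanishes on $\partial V$.

\smallskip
{\bf Case I: semisimple isotropy.} Then $T=0$ on $V$, and $R$ is nondegenerate with constant determinant. It cannot vanish on $\partial V$, so $V=M$.

\smallskip
{\bf Case II: unipotent isotropy.} There is an invariant form $\omega\neq0$ such that $T$ and $R$ are multiples of $\omega$ and $\omega^2$. So $\omega$ is bounded and tends to zero at $\partial V$. Write $\nabla\omega=c\,\omega\otimes\omega+c'\vol$, and define $E$ by $\iota_E\vol=\omega$. Then $E$ is bounded and $\nabla_E\omega=c'\omega$, so the orbits of $E$ cannot reach $\partial V$ in finite time. By (C), $d\omega=0$, which gives $c'=0$ as above. Now $|\nabla\omega|\lesssim|\omega|$, so $\omega$ cannot tend to zero along a path of finite length. Again $V=M$.
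\end{proof}

\section{Lorentz metrics}\label{seclor}

Let $\langle\cdot,\cdot\rangle$ be a metric as in Theorem~\ref{lorentz}. We suppose that $V\neq M$ and look for a contradiction. The symbols $\flat$ and $\sharp$ denote the duality given by this metric.

\medskip
{\bf Step 1: A bounded invariant null field.}
For a null line $\ell$, we say that the vectors of $\ell$, of $\ell^\perp$ and of $\RR^n$ have weight at least $1$, $0$ and $-1$ respectively. This filtration extends to all tensors, and is compatible with contractions. The line $\ell$ is \emph{aligned} with a tensor if the tensor has weight at least $0$.

Fix a null vector $X_0$ and an Iwasawa decomposition $H=CAU$. Here $C$ is compact, $U$ is the unipotent group fixing $X_0$, and $A$ consists of boosts. The boost which multiplies $X_0$ by $\lambda$ acts by $\lambda^j$ on the part of weight $j$ of a tensor.

\begin{lemma}\label{nullfield}
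There is a bounded invariant null vector field $X$ on $\hat V$ which tends to zero at $\partial V$. The line $\ell=\RR X$ is aligned with $\kappa$, and it is the only null line aligned with $\kappa^r$.
\end{lemma}

\begin{proof}
Put $v=\kappa_0^r$. Along a sequence tending to a point of $\partial V$, compare frames of $Q$ with convergent frames. We get $h_j\in H$ such that $h_j\kappa_0$ converges in each order. By (A), the limit of $h_jv$ is not in $Hv$. So this orbit is not closed and $h_j\to\infty$. Write $h_j=c_ja_jc_j'$, with $c_j,c'_j\in C$ and $a_j\in A$ contracting $X_0$, and assume that $c_j'\to c'$. Since $a_j$ expands the negative weights, $c'\kappa_0$ has weight at least $0$. We may replace $\kappa_0$ by $c'\kappa_0$.

Orbits of unipotent algebraic groups are closed~\cite{Rosenlicht,Birkes}. As $H=CAU$, this gives:

\smallskip
$(*)$ if $h_jv$ converges and $|h_jX_0|$ stays in a compact subset of $(0,\infty)$, then the limit lies in $Hv$.
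\smallskip

No element of $I$ multiplies $X_0$ by a scalar of modulus different from $1$. Otherwise we could multiply any $h_j$ on the right by a power of this element, and $(*)$ would make $Hv$ closed. In particular, no second null line is aligned with $v$, since the boosts preserving both lines would fix $v$. So $I$ preserves $\pm X_0$, and $X_0$ defines an invariant field $X$.

If $X$ were unbounded, some sequence $a_ju_jv$ would be bounded, with $u_j\in U$ and $a_j$ expanding $X_0$ by factors tending to infinity. The weight zero part $v_0$ of $u_jv$ does not depend on $j$, and the part of positive weight would tend to zero. Then $v_0\in Uv$, and a conjugate of $A$ under $U$ would fix $v$, which we have excluded. So $X$ is bounded. By $(*)$ and (A), it tends to zero at $\partial V$.
\end{proof}

{\bf Step 2: The geometry along $\ell^\perp$.}

\begin{lemma}\label{kundt}
If $Y\in\ell^\perp$, then $\nabla_YX\in\ell$.
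\end{lemma}

\begin{proof}
Consider the components of $\kappa^r$ in a parallel frame along the geodesic with initial velocity $Y$. They are analytic functions, since a locally homogeneous metric is analytic in suitable coordinates. Their derivatives at the origin are contractions of higher components of $\kappa$ with copies of $Y$, so they have weight at least $0$. Hence the parallel transport of $\ell$ stays aligned with $\kappa^r$. By uniqueness, $\ell$ is parallel along the geodesic.
\end{proof}

The bundle $\Sigma=\ell^\perp/\ell$ is Euclidean. By compactness of the set of null lines of $M$, its norm is uniformly comparable with the quotient of the auxiliary norm. We identify vectors of $\Sigma$ with linear forms on $\ell^\perp$ which vanish on $\ell$. For $v\in\Sigma$, the \emph{null rotation}
$$N_vY=\langle Y,X\rangle v-\langle Y,v\rangle X$$
does not depend on the representative of $v$. By Lemma~\ref{kundt}, there are an invariant one-form $\sigma$ and an invariant section $\tau$ of $\Sigma$ such that
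\begin{equation}\label{nablaX}
\nabla_YX=\sigma(Y)X+N_\tau Y\qquad\text{for all }Y.
\end{equation}
On $\ell^\perp$ put $\alpha=\sigma-\tau$ and $\beta=\sigma-2\tau$. For $Y\in\ell^\perp$ we then have
\begin{equation}\label{alphabeta}
\nabla_YX=\alpha(Y)X,\qquad \iota_YdX^\flat=\beta(Y)X^\flat .
\end{equation}
In particular $\ell^\perp$ is integrable.

For $K\in\g$, write $A_K=\nabla K$. If $Y$ is invariant, $\nabla_KY=A_KY$. We identify an element $N$ of the isotropy algebra $\ii$ at a point $x$ with $A_N(x)$. Then, at $x$,
\begin{equation}\label{bracket}
[K,N]=NK,\qquad A_{[K,N]}=[N,A_K].
\end{equation}
The algebra $\ii$ annihilates $X$, and it contains the Jordan components of its elements. Its nilpotent elements are the $N_v$, for $v$ in a subspace $F\subset\Sigma$. We put $k=\dim F$. Invariant one-forms and invariant vector fields tangent to $\ell^\perp$ are orthogonal to $F$.

\begin{lemma}\label{divfree}
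Every invariant vector field $e$ tangent to $\ell^\perp$ is divergence free. Moreover $\sigma(X)=0$, so that $\alpha$ and $\beta$ are sections of $\Sigma$.
\end{lemma}

\begin{proof}
The field $X$ is bounded and $\nabla_XX=\sigma(X)X$. So $X$ cannot tend to zero in finite time along one of its orbits, and it is complete on $\hat V$. By \eqref{nablaX} and (C), $\sigma(X)=\dv X=0$.

Next we show that $\nabla_Xe\in\ell$. Take $K\in\g$ with $K(x)=X(x)$, and let $A=A_K(x)$. Then $AX=0$. Since $\nabla_XX=0$, the tensor $A^j\cdot\kappa^r$ is the contraction of $\nabla^j\kappa^r$ with $j$ copies of $X$. It has weight at least $j$, so it vanishes for large $j$. Hence the semisimple part of $A$ lies in $\ii$ and annihilates $e$. The nilpotent part is a null rotation. Thus $\nabla_Xe=Ae\in\ell$, and $[e,X]=cX$ for a constant $c$.

Let $Y=e+bX$, where the function $b$ makes $Y$ orthogonal to $X$ for the auxiliary metric. Then $Y$ is bounded and $\nabla_YX=\alpha(e)X$, so $Y$ is complete too. Let $y(t)$ be an orbit of $Y$ and $\varphi_t$ the flow of $X$. We have $(\varphi_t)_*e=e+ctX$. So $\varphi_{\rho(t)}(y(t))$ is an orbit of $e$ whenever $\rho'+c\rho+b(y(t))=0$. This equation is linear, so $e$ is complete, and (C) applies.
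\end{proof}

{\bf Step 3: Killing fields along a geodesic which leaves $V$.}
Any two points of $M$ are joined by a broken timelike geodesic. So there is a timelike geodesic $\gamma:[0,1]\to M$ with $\gamma([0,1))\subset V$ and $\gamma(1)\notin V$. We lift $\gamma|_{[0,1)}$ to $\hat V$, and we write $\int\eta$ for the integral of a one-form $\eta$ along $\gamma|_{[0,t]}$. Define, at $\gamma(t)$,
$$p=|\langle\gamma',X\rangle|,\qquad \varepsilon=\frac1p\max_{\|K\|=1}|\langle K,X\rangle| .$$
We have $p\asymp|X|$, so $p\to0$ as $t\to1$. By \eqref{nablaX}, $p\asymp\exp\int\sigma$.

\begin{lemma}\label{epsilon}
The function $\varepsilon$ is not bounded away from zero.
\end{lemma}

\begin{proof}
At $\gamma(t)$, choose $K$ realizing the maximum, and write $\gamma'=cK+Y$ with $Y\in\ell^\perp$ and $|c|=1/\varepsilon$. If $\varepsilon\gtrsim1$, then $c$ and $Y$ are bounded. By (B), $\nabla_{\gamma'}X=cA_KX+\alpha(Y)X=O(|X|)$, so $X$ cannot tend to zero.
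\end{proof}

The eigenvalues of the elements of $\ii$ acting on $\g$ are imaginary. So $\delta(K)=\tr\ad K$ defines an invariant one-form $\delta$ on $\hat V$.

\begin{lemma}\label{delta}
(i) For every invariant field $e$ tangent to $\ell^\perp$, $\delta(e)=-k\alpha(e)$.

(ii) Along $\gamma$, we have $\varepsilon\gtrsim p^k\exp\int\delta$.
\end{lemma}

\begin{proof}
(i) Take $K$ with $K(x)=e(x)$. By \eqref{bracket}, $\ad K$ preserves $\ii$. On $\g/\ii=T_xM$ it acts as $\nabla e-A_K$, whose trace is $\dv e=0$. We have $A_KX=\alpha(e)X$, so $A_K$ induces a skew endomorphism $\Omega$ of $\Sigma$, and
\begin{equation}\label{adN}
[K,N_v]=-\alpha(e)N_v-N_{\Omega v}\qquad(v\in F).
\end{equation}
In particular $\Omega F\subset F$, and the trace of $\ad K$ on the null rotations of $\ii$ is $-k\alpha(e)$. The quotient of $\ii$ by the null rotations embeds in $\mathfrak{so}(\Sigma)$. There $\ad K$ acts as $-\ad\Omega$, with trace zero.

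(ii) In a frame of $Q$, the pairs $(K,\nabla K)$ fill a subspace of $\RR^n\oplus\mathfrak{so}(1,n-1)$ which does not depend on the frame. A basis of this subspace thus gives a basis of $\g$ at each point. Let $f$ be the absolute value of its determinant with respect to a fixed basis of $\g$. It depends only on the point of $\hat V$, since $I^0$ acts on $\g$ with determinant one. The flow of $K$ moves this basis by $\exp(-t\ad K)$, so $f\asymp\exp(-\int\delta)$.

We choose the basis to consist of:
\begin{itemize}
\item one field $K_-$ with $\langle K_-,X\rangle=1$;
\item fields whose values are $X$ and lifts of an orthonormal basis of $\Sigma$;
\item elements of $\ii$ whose images form a basis of the image of $\ii$ in $\mathfrak{so}(\Sigma)$;
\item the $N_v$, for $v$ in an orthonormal basis of $F$.
\end{itemize}
The last three groups span the hyperplane $\{K:\langle K,X\rangle=0\}$. By (B), we may measure volumes with the $1$-jets at $\gamma(t)$. The values of the second group span a volume $\asymp p$ in $\ell^\perp$. The images of the third group span a volume $\asymp1$. The fourth group spans a volume $\asymp p^k$. As the situation is triangular, these three groups together span a volume $\gtrsim p^{k+1}$. The distance from $K_-$ to the hyperplane is $\asymp1/(\varepsilon p)$. Hence $f\gtrsim p^k/\varepsilon$.
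\end{proof}

{\bf Step 4: The contradiction.}
We show that $\varepsilon\gtrsim1$, contrary to Lemma~\ref{epsilon}. Note that an invariant one-form which vanishes on $\ell^\perp$ is a constant multiple of $X^\flat$, and so is bounded.

\smallskip
{\bf Case I: $k=0$.} By Lemma~\ref{delta}(i), $\delta(X)=0$. So $\delta^\sharp$ is an invariant field tangent to $\ell^\perp$, and $\delta(\delta^\sharp)=0$. Hence $\delta$ is a multiple of $X^\flat$, and Lemma~\ref{delta}(ii) gives $\varepsilon\gtrsim1$.

\smallskip
From now on $k>0$. Put $\theta=\sigma+\delta/k$. Lemma~\ref{delta} becomes
\begin{equation}\label{theta}
\theta(e)=\tau(e)\ \text{ for invariant }e\in\ell^\perp,\qquad \varepsilon\gtrsim\exp\Big(k\int\theta\Big).
\end{equation}
In particular $\theta^\sharp$ is tangent to $\ell^\perp$.

We work at $x=\gamma(0)$, and evaluate forms on Killing fields at this point. Let $\chi(K)=\langle K,X\rangle(x)$ and $\g_0=\ker\chi$. Fix $K_-$ with $\chi(K_-)=1$, and put $e_-=K_-(x)$. Since $X^\flat$ is invariant, $\chi([K,K'])=dX^\flat(K,K')$. So \eqref{alphabeta} gives
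\begin{equation}\label{character}
\chi([K,K'])=\beta(K)\chi(K')\qquad(K\in\g_0,\ K'\in\g).
\end{equation}
Thus $\g_0$ is a subalgebra, and $\beta$ vanishes on $[\g_0,\g_0]$.

\smallskip
{\bf Case II: $\tau$ is not orthogonal to $F$.} Since $\sigma$ vanishes on $F$, the orthogonal projection $v$ of $\beta$ on $F$ is nonzero. By \eqref{bracket}, $[K_-,N_w]\in\g_0$ and $\beta([K_-,N_w])=\langle v,w\rangle$ for all $w\in F$. Let $e$ be an invariant field tangent to $\ell^\perp$, and let $K(x)=e(x)$. Apply $\beta$ to the identity
$$[K,[K_-,N_v]]=[[K,K_-],N_v]+[K_-,[K,N_v]].$$
Using \eqref{character} and \eqref{adN}, we get $0=(\beta(e)-\alpha(e))\langle v,v\rangle$, that is, $\tau(e)=0$. With $e=\theta^\sharp$, \eqref{theta} shows that $\theta$ is a multiple of $X^\flat$, and that $\varepsilon\gtrsim1$.

\smallskip
{\bf Case III: $\tau$ is orthogonal to $F$.} A representative of $\tau$ in $\ell^\perp$ is then fixed by $\ii$. Indeed, the null rotations of $\ii$ annihilate it. A semisimple element of $\ii$ sends it into $\ell$ and annihilates $\ell$, so it annihilates it too. Taking $e=\theta^\sharp-\tau$ in \eqref{theta}, we find that $\theta=\tau$ on $\ell^\perp$. So $\beta$ extends to the invariant one-form
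$$\tilde\beta=\sigma-2\theta=-\sigma-2\delta/k .$$

The algebra $\g$ acts transitively on the local space of leaves of $\ell^\perp$; let $\aa$ be the kernel of this action. By Lie's classification on the line~\cite{Olver}, in a suitable coordinate $u$ the algebra $\g/\aa$ is spanned by the first one, two or three of the fields $\partial_u$, $u\partial_u$, $u^2\partial_u$. Its elements are determined by their $2$-jets. By \eqref{character}, this means that
\begin{equation}\label{kernel}
\aa=\{K:\ \chi(K)=0,\ \tilde\beta(K)=0,\ \tilde\beta([K_-,K])=0\}.
\end{equation}
For $N\in\ii$ we have $\tilde\beta([K_-,N])=\tilde\beta(Ne_-)=0$, by invariance. Hence $\ii\subset\aa$.

\begin{lemma}\label{affine}
In Case III, $\dim\g/\aa\leq2$.
\end{lemma}

\begin{proof}
Let $N=N_v$ for a unit vector $v\in F$, and let $\zeta=-[[K_-,N],N]$. By \eqref{bracket}, at $x$ we have $\zeta=-N^2e_-=X$ and $A_\zeta=-[N,[N,A_{K_-}]]$. By \eqref{nablaX}, $A_{K_-}X\equiv\tau$ modulo $\ell$. Also $N^2Y=-\langle Y,X\rangle X$ for all $Y$. For $Y\in\ell^\perp$ this gives
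$$A_\zeta Y=-N^2A_{K_-}Y+2NA_{K_-}NY=-\tau(Y)X+2\langle Y,v\rangle\tau(v)X=N_\tau Y .$$
Two skew endomorphisms which agree on a hyperplane are equal, so $A_\zeta=N_\tau$. For any $K\in\g$, it follows that $[K,\zeta](x)=N_\tau K-\nabla_KX=-\sigma(K)X$. In other words,
$$\Xi(K):=[K,\zeta]+\sigma(K)\zeta\in\ii .$$
The Jacobi identity for $K_-,K,\zeta$, evaluated at $x$, now reads
$$\sigma([K_-,K])\,X=\Xi(K_-)K(x)-\Xi(K)e_- .$$
Take the scalar product with $e_-$, and put $\eta=\Xi(K_-)e_-$. We get
$$\sigma([K_-,K])=-\langle K(x),\eta\rangle\qquad\text{for all }K\in\g .$$
The vector $\eta$ is the value of the Killing field $L=[K_-,\Xi(K_-)]$, which lies in the ideal $\aa$. On commutators $\sigma=-\tilde\beta$, and $\tilde\beta$ vanishes on $\aa$. So the choice $K=L$ gives $\langle\eta,\eta\rangle=0$. As $\eta$ is orthogonal to both $X$ and $e_-$, it is zero. Thus the third condition in \eqref{kernel} always holds.
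\end{proof}

By Lemma~\ref{affine}, there is $K_*$ with $\chi(K_*)\neq0$ and $[\g,K_*]\subset\RR K_*+\aa$. The elements of $\aa$ are everywhere orthogonal to $X$. So the function $\psi=\langle K_*,X\rangle$ satisfies $K\cdot\psi=c(K)\psi$, with constants $c(K)$. Therefore $\psi$ does not vanish along $\gamma$, and $d\log|\psi|$ is an invariant form. By \eqref{character} this form equals $\beta$ on $\ell^\perp$, so it differs from $\tilde\beta$ by a multiple of $X^\flat$. Hence
$$|\psi|\asymp\exp\int\tilde\beta\asymp p\,\exp\Big(-2\int\theta\Big).$$
But $|\psi|\lesssim p$, by (B). So $\exp\int\theta\gtrsim1$, and \eqref{theta} gives $\varepsilon\gtrsim1$.

This completes the proof of Theorem~\ref{lorentz}. Corollary~\ref{dense} follows from it and from Gromov's theorem. \qed

\begin{remark}
Compactness is needed, even for analytic metrics in dimension three. On the anti-de Sitter quadric $2(aa'+bb')=-1$, with its metric $g_0=2(da\,da'+db\,db')$, consider
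$$g=g_0+a^4(a\,db-b\,da)^2 .$$
This is a Lorentz metric, because $a\,db-b\,da$ is null for $g_0$. Where $a\neq0$, the coordinates $z=1/a$, $u=b/a$, $v=b'/a$ put it in the form of a Siklos wave,
$$g=z^{-2}(dz^2+2\,du\,dv+z^{-6}du^2).$$
The Killing fields $\partial_u$, $\partial_v$ and $z\partial_z+4u\partial_u-2v\partial_v$ are transitive there. However, $\Ric+2g=-24\,a^4(a\,db-b\,da)^2$ vanishes exactly on $\{a=0\}$. This example conflicts with the local statement~\cite[Theorem 1]{DM}. No result of that paper is used here.
\end{remark}

\section{Quasihomogeneous compact examples}\label{secex}

We first prove Theorem~\ref{connections} for $n=6$.

\medskip
{\bf Step 1: The manifold.}
Take two copies of $\CC\times\CC\times\RR\times\RR$, with coordinates $(w,z_i,q_i,y)$ for $i=0,1$, and their open subsets
$$\Omega_0=\{q_0>0,\ |w|^2q_0<1\},\qquad\Omega_1=\{q_1<0,\ |w|^2q_1>-1\}.$$
Let $\tilde M$ be obtained by gluing the parts where $w\neq0$ according to
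\begin{equation}\label{glue}
z_0-z_1=u(w):=\frac1{w^2\bar w},\qquad q_0-q_1=\frac1{|w|^2}.
\end{equation}
The functions $s=|w|^2q_0=1+|w|^2q_1$ and $\rho=q_0(1-s)=-q_1s$ are analytic on $\tilde M$. They satisfy $\rho>0$ and $\rho|w|^2=s(1-s)$. The map $(\log\rho,\ \sqrt\rho\,w,\ s-\frac12)$ makes $\tilde M$ a principal $(\CC\times\RR)$-bundle over $\RR\times S^2$, the group acting by translations in $(z_i,y)$.

For $a\in\CC^*$, put
$$D_a(w,z_i,q_i,y)=(aw,\ a^{-2}\bar a^{-1}z_i,\ |a|^{-2}q_i,\ |a|^6y).$$
Let $G$ be the group generated by the $D_a$ and by the translations in $z_i$, $q_i$ and $y$. It acts on both copies of $\CC^2\times\RR^2$ and commutes with the gluing. Both $G$ and the gluing preserve the coordinate volume form $\vol$. The translations in $q_i$ act only locally on $\tilde M$. The Lie algebra of $G$ is transitive exactly where $w\neq0$.

Let $\mu$ be a nonreal root of $t^3-t-1$; the real root is $|\mu|^{-2}\neq1$. Then
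$$\Lambda=\{(P(\mu),P(|\mu|^{-2})):P\in\ZZ[t]\}$$
is a lattice in $\CC\times\RR$, preserved by multiplication by $(\mu,|\mu|^{-2})$. Choose $a_0$ with $a_0^{-2}\bar a_0^{-1}=\mu$, so that $|a_0|^6=|\mu|^{-2}$. The map $D_{a_0}$ normalizes $\Lambda$ and multiplies $\rho$ by $|a_0|^{-2}\neq1$. Hence $\Gamma=\langle D_{a_0}\rangle\ltimes\Lambda$ acts freely, properly and cocompactly on $\tilde M$. The quotient $M$ is a $3$-torus bundle over $S^1\times S^2$.

\medskip
{\bf Step 2: An invariant connection.}
Let $u'$ and $u''$ be the real first and second differentials of $u$. We have
$$u'(\xi)=-u\Big(2\frac\xi w+\frac{\bar\xi}{\bar w}\Big),\qquad (u')^{-1}(\eta)=-\frac w3\Big(2\frac\eta u-\frac{\bar\eta}{\bar u}\Big)=-\frac{w|w|^2}3(2w\eta-\bar w\bar\eta).$$
By \eqref{glue}, the one-form
$$\theta=dq_i-\tfrac23\operatorname{Re}(w\,dz_i)$$
does not depend on $i$. For a curve $c$ in $\{w\neq0\}$, put $\xi_0=(u')^{-1}\dot z_0$ and $\xi_1=-(u')^{-1}\dot z_1$, so that $\dot w=\xi_0+\xi_1$. Consider the equations
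\begin{equation}\label{spray}
\begin{gathered}
\ddot z_0=u''(\xi_0,\xi_0),\qquad\ddot z_1=-u''(\xi_1,\xi_1),\qquad\ddot w=-2(u')^{-1}u''(\xi_0,\xi_1),\\
\tfrac{d}{dt}\theta(\dot c)=0,\qquad\ddot y=0 .
\end{gathered}
\end{equation}
The first three are compatible with $\ddot z_0-\ddot z_1=u''(\dot w,\dot w)+u'(\ddot w)$. So \eqref{spray} is the geodesic equation of a $G$-invariant torsion free connection $\nabla^0$ on $\{w\neq0\}$.

\begin{lemma}
The Christoffel symbols of $\nabla^0$ are polynomial in both charts.
\end{lemma}

\begin{proof}
The expression $u''(\xi,\xi')/u$ is bilinear, with constant coefficients, in the pairs $(\xi/w,\bar\xi/\bar w)$ and $(\xi'/w,\bar\xi'/\bar w)$. In chart $i$, the quotient $\xi_i/w$ is $|w|^2$ times a polynomial. Since $u|w|^4=\bar w$, it follows that $\ddot z_i$ is polynomial. The other quotient is $\xi_{1-i}/w=\dot w/w-\xi_i/w$, and its pole is cancelled by the same factor $|w|^2$. So $\ddot w$ is polynomial. Finally $\ddot q_i=\frac23\operatorname{Re}(\dot w\dot z_i+w\ddot z_i)$.
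\end{proof}

{\bf Step 3: Unimodularity and failure of homogeneity.}
The velocities $\dot q_i$ and $\dot y$ do not occur in these accelerations, so $\partial_q$ and $\partial_y$ are parallel. Hence the $G$-invariant one-form $\lambda$ defined by $\nabla^0\vol=\lambda\otimes\vol$ vanishes on $\partial_q$ and $\partial_y$.

In chart $0$, let $Z=|w|^4(w\partial_w+\bar w\partial_{\bar w})$. Since $Z\cdot z_1=3\bar w$ and $Z\cdot q_1=2|w|^2$, this field is polynomial in chart $1$ as well. It satisfies $\theta(Z)=0$ and $\dv Z=6|w|^4$. The connection
$$\nabla=\nabla^0+(\lambda\otimes dy+dy\otimes\lambda)\otimes\partial_y+\theta\otimes\theta\otimes Z$$
is torsion free, $G$-invariant and polynomial in both charts. The added tensor has trace $\lambda$, so $\nabla\vol=0$. Thus $\nabla$ descends to an analytic unimodular connection on $M$, which is locally homogeneous where $w\neq0$.

Its Christoffel symbols are trace free and satisfy $\Gamma^j_{ql}=\theta_lZ^j$. Therefore
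$$\Ric(\partial_q,\partial_q)=\sum_j\partial_j\Gamma^j_{qq}-\sum_{j,l}\Gamma^j_{ql}\Gamma^l_{qj}=\dv Z-\theta(Z)^2=6|w|^4 .$$
On the other hand, for $a>0$ the map $D_a$ fixes the origin of each chart, and its eigenvalues there are $a$, $a^{-3}$, $a^{-2}$, $a^6$. No two of these exponents add up to zero, so $\Ric$ vanishes at the origin. By translation, it vanishes on $\{w=0\}$. Hence $\nabla$ is not locally homogeneous near any point of this submanifold.

For $n>6$, take the product with a flat torus. This proves Theorem~\ref{connections}. \qed

\medskip
To obtain a metric, we pass to a bundle over $M$ whose tangent bundle is self-dual.

\begin{proof}[Proof of Theorem~\ref{metrics}]
Let $L_m=SL(m,\RR)\ltimes M_m(\RR)$, the action being left multiplication. This group has a cocompact lattice. Indeed, let $\mathcal O$ be an order in a central division algebra of degree $m$ over $\mathbb Q$ which splits over $\RR$. Its group $\mathcal O^1$ of elements of reduced norm one is a cocompact lattice in $SL(m,\RR)$~\cite[\S6.8]{Morris}, and we take $\mathcal O^1\ltimes\mathcal O$.

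Let $\Delta$ be a cocompact lattice in $L=L_6\times L_7$. Embed $SL(6,\RR)$ in $L$ by the identity in the first factor, and by $h\mapsto\operatorname{diag}({}^th^{-1},1)$ in the second. As a module over $SL(6,\RR)$,
$$\RR^6\oplus\operatorname{Lie}(L)=\mathfrak{sl}_6\oplus\mathfrak{sl}_7\oplus\big(\RR^6\oplus(\RR^6)^*\big)^{\oplus7}\oplus\RR^7,$$
with trivial action on the last summand. It carries an invariant quadratic form of signature
$$(20,15)+(21,27)+(42,42)+(4,3)=(87,87).$$

Let $B$ be the bundle of unimodular frames of $\tilde M$, and let $P=B\times_{SL(6,\RR)}L$. The connection $\nabla$ identifies $TP/L$ with the vector bundle associated to $B$ and to the module above. So $P$ has an analytic metric $g_1$, invariant under the right action of $L$ and under the lifted local action of $G$.

To make the failure of homogeneity visible, we add a flat factor. Let $G$ act on $W=\CC\times\RR$ through $D_a\mapsto(a^{-2}\bar a^{-1},|a|^6)$, the translations acting trivially. Let $g_2$ be the metric of signature $(3,3)$ on $W\oplus W^*$ given by duality. Let $x$ be the null linear coordinate on $W^*$ which $D_a$ multiplies by $|a|^{-6}$, and let $\phi=|w|^{12}$. On $P\times(W\oplus W^*)$, put
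$$g=g_1+g_2+\phi\,dx^2 .$$
This metric has signature $(90,90)$. It is invariant under $G$, under $L$ and under the translations of $W\oplus W^*$, so it is locally homogeneous where $w\neq0$. It descends to the quotient by $\Delta$, $\Gamma$ and $\Lambda\oplus\Lambda^*$, which is a compact connected manifold.

As for any pp-wave, the curvature of $g$ is that of $g_1$, together with the components $R(Y,\partial_x,Y',\partial_x)=\pm\frac12\Hess\phi(Y,Y')$ for $Y,Y'$ tangent to $P$. Let $d$ and $d_1$ be the dimensions of the nullity spaces $\{Y:R(Y,\cdot)=0\}$ of $g$ and $g_1$. Then $d=d_1+6$ where $\Hess\phi=0$, and $d\leq d_1+5$ elsewhere.

On $\{w=0\}$, the function $\phi$ vanishes together with its differential and its Hessian. Since $\phi$ is not identically zero near a point of this set, the point is a limit of points where $\Hess\phi\neq0$. As $d_1$ is upper semicontinuous, $d$ is not locally constant there. So $g$ is not locally homogeneous. Products with flat tori give all the signatures $(p,q)$ with $p,q\geq90$.
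\end{proof}

\end{document}
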